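\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{{\bf C}}
\newcommand{\RR}{{\bf R}}
\newcommand{\NN}{{\bf N}}
\newcommand{\liea}{{\mathfrak a}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\lieh}{{\mathfrak h}}
\newcommand{\lien}{{\mathfrak n}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The Casselman--Wallach Theorem without Admissibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
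We decide which smooth Fr\'echet representations of moderate growth of a linear real reductive group are determined by their $(\lieg,K)$-modules. Neither admissibility nor $Z(\lieg)$-finiteness is assumed. In particular the uniqueness, extension and closed range theorems of Casselman and Wallach hold for all representations generated by finitely many $K$-types. The proof factors the action of the group algebra through finitely many $K$-types, uniformly over the continuous spectrum. As applications we obtain an archimedean analogue of Bernstein's finiteness theorems, and global characters for non-admissible representations.
\end{abstract}

\section*{Introduction}

The theory of $(\lieg,K)$-modules replaces a representation of a real reductive group $G$ by its $K$-finite vectors. The theorem of Casselman and Wallach \cite{Ca,Wa} says that nothing is lost in this step if the module is admissible and finitely generated. Such a module has exactly one completion to a smooth Fr\'echet representation of moderate growth, module maps extend to the completions, and the extensions have closed range.

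Admissibility usually fails as soon as one restricts to a subgroup, forms a tensor product, considers functions on a homogeneous space, or lets a parameter vary. Januszewski \cite{Ja} showed that much of the algebraic theory survives, and constructed characters for categories of non-admissible modules with a view to branching problems. On the analytic side arbitrary smooth representations have become a standard tool, cf.\ \cite{CS,JSY}. In this paper we determine how far the link between the two sides extends.

By a {\em smooth representation} we always mean a smooth representation of moderate growth on a Fr\'echet space $E$. Its $K$-isotypic components $E_\gamma$ are Fr\'echet spaces, and we put $E_K=\bigoplus_\gamma E_\gamma$. A homomorphism $E_K\to F_K$ of $(\lieg,K)$-modules is {\em continuous} if it is continuous on each $E_\gamma$. For admissible $E$ this is no condition.

Some hypothesis is needed, as the group ${\rm SL}_2(\RR)$ shows. Let $D_n$, $n\geq2$, be the discrete series representation of lowest weight $n$. Let $E$ be the space of smooth vectors in the Hilbert sum of the $D_n$, and let $F=\prod_nD_n^\infty$. Each $K$-type occurs in only finitely many $D_n$, so the inclusion $E\to F$ is bijective on $K$-finite vectors. It is not surjective. Here the minimal $K$-types of the constituents escape to infinity, while the growth of their matrix coefficients stays bounded.

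We show that this is the only obstruction. A seminorm $p$ on $E$ has {\em exponent $m$} if $p(gv)\leq\|g\|^mp(v)$ for all $g$ and $v$. We say that $E$ is of {\em bounded type} if it has the following property.
\begin{itemize}
\item[(B)] For every $m$ there is a finite set $S$ of $K$-types such that no non-zero continuous seminorm of exponent $m$ vanishes on all $E_\gamma$, $\gamma\in S$.
\end{itemize}
This holds if $E$ is generated by finitely many $K$-types, i.e.\ if the translates of finitely many $E_\gamma$ span a dense subspace. The spaces $E_\gamma$ may be infinite-dimensional, and no condition is imposed on the action of $Z(\lieg)$.

\begin{theorem}\label{thm:main}
For a smooth representation $E$ the following are equivalent.
\begin{itemize}
\item[(i)] $E$ is of bounded type.
\item[(ii)] For every smooth representation $F$, all continuous homomorphisms $E_K\to F_K$ and $F_K\to E_K$ extend to continuous $G$-maps $E\to F$ resp.\ $F\to E$.
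\item[(iii)] For every smooth representation $F$, all continuous isomorphisms $E_K\to F_K$ extend to isomorphisms $E\to F$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:closed}
Let $\varphi:E\to F$ be a continuous $G$-map of smooth representations, with $E$ of bounded type. Then $\varphi(E)$ is closed if and only if every $\varphi(E_\gamma)$ is closed.
\end{corollary}

Thus the Casselman--Wallach theorem remains true when admissibility is dropped and finite generation is understood as generation by finitely many $K$-types. For complexes of such representations, exactness and the Hausdorff property of homology can be tested one $K$-type at a time. In a branching problem the theorem applies to every subrepresentation of the restriction which is generated by finitely many $K$-types, with or without continuous spectrum.

For $p$-adic groups the corresponding picture is due to Bernstein \cite{Be}. The representations generated by their vectors fixed under a suitable compact open subgroup are stable under subquotients, and they are determined by these vectors. Theorem \ref{thm:bernstein} below is an archimedean analogue. Theorem \ref{thm:character} extends the existence of Harish-Chandra's global character to representations with infinite $K$-multiplicities.

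The closest earlier results known to us concern families of admissible representations. Bernstein and Kr\"otz \cite{BK} proved the globalization theorem for holomorphic families of principal series over bounded parameter sets. Van der Noort \cite{vdN} and Wallach \cite{Wa2} studied families of Harish-Chandra modules, locally in the parameter. The Paley--Wiener theorems of Arthur \cite{Ar} and Delorme \cite{De} describe the Fourier transform on one particular function space. The recent comparison theorem of Xiao and Yu \cite{XY} concerns representations of finite length. Our problem differs in two ways. The parameter runs to infinity, also along the reducibility hyperplanes. And a Banach representation has in general no decomposition into irreducibles to which a theorem about families could be applied.

We therefore prove an identity in the group algebra (Theorem \ref{thm:factor}), which can be checked on tempered representations and then holds in all representations under consideration. It is obtained by induction over the reducibility hyperplanes of induced representations. The use of Dirac sequences in section \ref{sec:generators} is an idea of Bernstein and Kr\"otz, to which we add uniformity in vertical strips. Functions of the parameter are turned into elements of the group algebra by Arthur's multiplier theorem. We use the classical Casselman--Wallach theorem, for $G$ and its Levi subgroups, and do not reprove it. We treat only linear groups, and we do not characterize the modules which admit a smooth completion.

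The paper is organized as follows. After fixing notation we state the factorization theorem in the first section and deduce Theorem \ref{thm:main} from it. The second section contains the applications. Sections three and four provide generators of induced representations and multipliers. The factorization theorem is proved in the last section.

\section*{Notation and terminology}

General references are \cite{Kn,Wa}.

\subsection*{Reductive groups}

Throughout, $G$ is an open subgroup of the group of real points of a connected reductive algebraic group over $\RR$. Levi subgroups are again of this kind. We fix a maximal compact subgroup $K$ and a minimal parabolic subgroup $MAN$. Gothic letters denote complexified Lie algebras, and a subscript $0$ denotes real ones. Let $\lieh\supseteq\liea$ be the complexification of a Cartan subalgebra of the Lie algebra of $MA$, and let $W=W(\lieg,\lieh)$. We fix an invariant form $\langle\cdot,\cdot\rangle$ which is positive on $\lieh_\RR=i(\lieh_0\cap\mathfrak m_0)+\liea_0$. Real parts in $\lieh^*$ refer to this real form. We put $\|g\|=\exp{\rm dist}(gK,K)$. This function is submultiplicative and bi-$K$-invariant.

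Let $\Omega$ and $\Omega_K$ be the Casimir elements of $G$ and $K$. The size $|\gamma|$ of a $K$-type is defined by $|\gamma|^2=1+\gamma(\Omega_K)$. The element $\Delta=2\Omega_K-\Omega$ is elliptic. Hence for every $k$ there are $j$ and $f_0,f_1\in C^k_c(G)$, supported where $\log\|g\|\leq1$, with
\begin{equation}\label{eq:parametrix}
\delta_1=f_0+f_1*\Delta^j,
\end{equation}
and similarly with $\Delta^j$ on the left. We use the theorem of Dixmier and Malliavin \cite{DM}: every smooth vector is a finite sum of vectors $\pi(f)v$ with $f\in C_c^\infty(G)$ and $v$ smooth. In particular, for every $n$, each element of $C_c^\infty(G)$ is a finite sum of $n$-fold products.

\subsection*{Representations}

The letter $S$ always denotes a finite set of $K$-types, $e_S$ the corresponding idempotent measure on $K$, and $E_S=e_SE$. A Banach representation $(\pi,B)$ has exponent $m$ if its norm has. After passing to an equivalent norm this holds for some $m$. We say that $B$ is {\em generated by $S$} if $\pi(G)B_S$ spans a dense subspace, and {\em cogenerated by $S$} if $e_S\pi(G)v=0$ implies $v=0$. The smooth vectors form a smooth representation $B^\infty$.

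The topology of a smooth representation $E$ is defined by the continuous seminorms $p$ which have an exponent. The completion $E_p$ with respect to $p$ is a Banach representation. Condition (B) says that all $E_p$ of exponent $m$ are generated by one finite set of $K$-types.

\subsection*{Induced families}

Let $P=LU$ be a parabolic subgroup with $MA\subseteq L$, and let $\liea_L\subseteq\liea$ correspond to the split center of $L$. Let $\tau$ be an irreducible admissible smooth representation of $L$, and let $\Lambda_\tau\in\lieh^*$ represent its infinitesimal character. The {\em family} attached to $(P,\tau,\Lambda_\tau)$ consists of the normalized induced representations
$$
\pi_\lambda=\Ind_P^G(\tau\otimes e^\lambda),\qquad\lambda\in\liea_L^*,
$$
realized on a fixed space $E$ of smooth functions on $K$. The infinitesimal character of $\pi_\lambda$ is $\Lambda_\tau+\lambda$, and $U(\lieg)$ acts polynomially in $\lambda$. A Hilbert globalization of $\tau$ gives a $K$-invariant Hilbert norm on $E$. For bounded $\re\lambda$ we have $\|\pi_\lambda(g)\|\leq C\|g\|^m$ with fixed $C$ and $m$. The contragredients again form a family, in the variable $-\lambda$. We need three facts.
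\begin{itemize}
\item[(a)] $\pi_\lambda$ has finite length, and its composition factors do not depend on the choice of $P$ with Levi factor $L$.
\item[(b)] $\pi_\lambda$ is irreducible outside a countable union of real hyperplanes $\re\langle\alpha,\lambda\rangle=c$, where $\alpha$ is a root of $\liea_L$ in $\lieg$.
\item[(c)] The Plancherel measure of $G$ is carried by the $\pi_\lambda$ with $\lambda$ imaginary and $\tau$ a discrete series representation modulo the split center, on which it is trivial. Only finitely many of these families contain a given $K$-type.
\end{itemize}
Statements (a) and (c) are due to Harish-Chandra. For (b) see \cite{SV,Re}; we recall the argument. Write $\tau$ as the Langlands quotient for a parabolic subgroup $Q$ of $L$ and a parameter $\nu$. Then $\pi_\lambda$ is the image of the standard intertwining operator from $QU$ to $\bar QU$. Outside finitely many hyperplanes as in (b), $\re(\nu+\lambda)$ is strictly dominant for a parabolic subgroup $P_1$ with the same Levi factor as $Q$, and $P_1\cap L=Q$. The operator from $P_1$ to $\bar P_1$ has irreducible image, and it is the composite of the operators along $P_1,QU,\bar QU,\bar P_1$. The first and the last of these are products of corank one operators for roots outside $L$. They are holomorphic and invertible outside countably many further hyperplanes.

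\section{Globalizations}

Let $\cA_m$ be the space of smooth functions on $G$ all of whose two-sided derivatives lie in $L^1_m=L^1(G,\|g\|^mdg)$. It is a Fr\'echet algebra and a smooth representation of $G\times G$, and it acts in every Banach representation of exponent $m$. Let $\cJ_{m,S}\subseteq\cA_m$ be the set of all integrals
\begin{equation}\label{eq:J}
T=\int_Z\delta_{x(z)}*a(z)*\delta_{y(z)}\,dz.
\end{equation}
Here $Z$ is a $\sigma$-finite measure space, the maps $x,y:Z\to G$ and $a:Z\to e_S\cA_me_S$ are measurable, and
$$
\int_Z\|x(z)\|^s\,\|y(z)\|^s\,p(a(z))\,dz<\infty
$$
for all $s$ and all continuous seminorms $p$ on $\cA_m$. This is a subalgebra, stable under $Z(\lieg)$ and under left and right convolution with $C_c^\infty(G)$. It grows with $S$ and shrinks as $m$ increases.

The following result will be proved in section \ref{sec:factor}.

\begin{theorem}\label{thm:factor}
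For every $m$ and every finite set $S_0$ of $K$-types there is a finite set $S$ with the following property. For each $f\in C_c^\infty(G)$ there is a $T\in\cJ_{m,S}$ such that $\pi(f)=\pi(T)$ in all Banach representations of exponent $m$ which are generated or cogenerated by $S_0$.
\end{theorem}

The essential point is that $x$ and $y$ in \eqref{eq:J} decay to every order, although $S$ depends only on $m$ and $S_0$.

\begin{corollary}\label{cor:estimate}
Let $m,S_0,S$ be as above. For every $s$ there are $j$ and $C$ such that
$$
\|v\|\leq C\sup_{y\in G}\|y\|^{-s}\left(\|e_S\pi(y)v\|+\|e_S\pi(y)\Delta^jv\|\right)
$$
for all smooth vectors $v$ in all closed subquotients of Banach representations of exponent $m$ generated or cogenerated by $S_0$.
\end{corollary}

\begin{proof}
The identity $\pi(f)=\pi(T)$ passes to subquotients. Put $|v|_s=\sup_y\|y\|^{-s}\|e_S\pi(y)v\|$. By \eqref{eq:J},
$$
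\|\pi(f)v\|\leq\int_Z\|x\|^m\,\|a\|_{L^1_m}\,\|e_S\pi(y)v\|\,dz\leq C_f\,|v|_s,
$$
where $C_f$ does not depend on the representation. The best constant $C_f$ is a lower semicontinuous seminorm in $f$. By Baire's theorem it is bounded by $C\|f\|_{C^k}$, for some $k$, on the functions supported where $\log\|g\|\leq2$. By approximation the estimate holds for the functions $f_0,f_1$ in \eqref{eq:parametrix}. Now use $v=\pi(f_0)v+\pi(f_1)\Delta^jv$.
\end{proof}

Without admissibility $K$-finite vectors need not be analytic, so the next statement requires a proof.

\begin{lemma}\label{lem:intertwine}
Let $E,F$ be smooth representations and $\varphi:E_K\to F_K$ a continuous homomorphism. Then $\varphi(e_Sgv)=e_Sg\varphi(v)$ for all $v\in E_K$, $g\in G$ and $S$.
\end{lemma}

\begin{proof}
The heat kernel $h_t$ of $\Delta$ decays faster than all powers of $\|g\|$ and is invariant under conjugation by $K$. It defines on each $E_\gamma$ and $F_\gamma$ a differentiable semigroup with generator $-\Delta$. The derivative of $u\mapsto h_{t-u}\varphi(h_uv)$ vanishes, so $\varphi(h_tv)=h_t\varphi(v)$. By Nelson \cite{Ne}, $h_tv$ and $h_t\varphi(v)$ are analytic vectors in every Banach completion. Replace $v$ by $h_tv$ and apply a continuous linear functional. Then both sides of the asserted identity are real analytic in $g$. They have the same derivatives at the points of $K$, which meets every component of $G$. So they agree, and we let $t\to0$.
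\end{proof}

\begin{proposition}\label{prop:extend}
Let $B$ be a Banach representation which is generated or cogenerated by finitely many $K$-types, and let $E$ be any smooth representation. Then every continuous homomorphism $\varphi:E_K\to(B^\infty)_K$ extends to a continuous $G$-map $E\to B$.
\end{proposition}

\begin{proof}
Take $S$ from Corollary \ref{cor:estimate}. There is a continuous seminorm $p$ on $E$, of some exponent $s$, with $\|\varphi(w)\|\leq p(w)$ for $w\in E_S$. For $v\in E_K$, Lemma \ref{lem:intertwine} gives
$$
\|e_S\pi(y)\varphi(v)\|\leq p(e_Syv)\leq C\|y\|^sp(v).
$$
Apply this to $v$ and $\Delta^jv$, and use the corollary with this $s$. We get $\|\varphi(v)\|\leq C(p(v)+p(\Delta^jv))$. So $\varphi$ extends continuously, and the extension is equivariant by the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i). A continuous homomorphism $F_K\to E_K$ extends to maps $F\to E_p$ for all $p$, by Proposition \ref{prop:extend}. Hence it extends to $F\to E$.

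Now let $\varphi:E_K\to F_K$ be a continuous homomorphism, and let $q$ be a continuous seminorm of exponent $m$ on $F$. Let $B$ be the closure of $\varphi(E_K)$ in $F_q$. It is $G$-stable by Lemma \ref{lem:intertwine}. We claim that $B$ is generated by the set $S$ which (B) attaches to $m$. Otherwise $B$ has a non-zero quotient killed by $e_S$. Choose a $K$-type $\gamma$ of this quotient and divide further by $\{v:e_\gamma Gv=0\}$. The result is a non-zero quotient $B'$ which is killed by $e_S$ and cogenerated by $\gamma$. Proposition \ref{prop:extend} gives a continuous $G$-map $E\to B'$ with dense image. The norm of $B'$ pulls back to a non-zero seminorm of exponent $m$ vanishing on $E_S$, contrary to (B). This proves the claim. Proposition \ref{prop:extend} now applies to $B$, so $q\circ\varphi$ is continuous for the topology of $E$. As $q$ was arbitrary, (ii) follows.

A continuous isomorphism $E_K\to F_K$ has a continuous inverse by the open mapping theorem. Therefore (ii) implies (iii).

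Finally suppose that (B) fails for some $m$. Let $S_1\subseteq S_2\subseteq\cdots$ exhaust the $K$-types, and let $q_1\leq q_2\leq\cdots$ define the topology of $E$. There are non-zero continuous seminorms $p_n$ of exponent $m$ which vanish on $E_{S_n}$. After rescaling them we find $v_n\in E_K$ with $p_n(v_n)>n\,q_n(v_n)$. Put $p=\sum_np_n$ and
$$
F=\{v\in E:\ p(Dv)<\infty\ \text{for all}\ D\in U(\lieg)\}.
$$
With the seminorms $q_n$ and $p\circ D$ this is a Fr\'echet space. The inequality $p(Dgv)\leq\|g\|^mp((\Ad(g^{-1})D)v)$ and Taylor's formula show that it is a smooth representation. On each $E_S$ the sum defining $p$ is finite, so $F_\gamma=E_\gamma$ as Fr\'echet spaces. But $p$ is not continuous on $E_K$ for the topology of $E$. So the identity $E_K\to F_K$ does not extend, and (iii) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
If $\varphi(E)$ is closed, so is $\varphi(E_\gamma)=\varphi(E)\cap F_\gamma$. For the converse note that bounded type passes to quotients. So we may assume that $\varphi$ is injective with dense image. Then $\varphi(E_\gamma)$ is dense and closed in $F_\gamma$, and $\varphi$ is an isomorphism by Theorem \ref{thm:main}.
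\end{proof}

\section{Applications}

In this section $m$, $S_0$ and $S$ are as in Theorem \ref{thm:factor}.

\subsection*{Finitely generated Banach representations}

\begin{theorem}\label{thm:bernstein}
Let $(\pi,B)$ and $(\pi',B')$ be Banach representations of exponent $m$, each generated or cogenerated by $S_0$.
\begin{itemize}
\item[(i)] Every closed subquotient of $B$ is generated and cogenerated by $S$.
\item[(ii)] Every $v\in B^\infty$ is an integral $\int_Z\pi(x(z))v(z)\,dz$ with $v(z)\in B_S^\infty$, where $\int_Z\|x(z)\|^sp(v(z))\,dz<\infty$ for all $s$ and all continuous seminorms $p$ on $B^\infty$.
\item[(iii)] Restriction identifies the continuous $G$-maps $B^\infty\to B'^\infty$ with the continuous $e_SC_c^\infty(G)e_S$-linear maps $B_S^\infty\to B_S'^\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
By Corollary \ref{cor:estimate} a subquotient killed by $e_S$ is zero, and (i) follows. For (ii) write $v=\sum\pi(f_i)v_i$ and apply Theorem \ref{thm:factor} to the $f_i$.

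For (iii) let $\varphi:B_S^\infty\to B_S'^\infty$ be given. By continuity it commutes with $e_S*u*e_S$ for every compactly supported distribution $u$. To a finite sum $v=\sum\pi(g_i)v_i$ with $v_i\in B_S^\infty$ attach $v'=\sum\pi'(g_i)\varphi(v_i)$. Then
$$
e_S\pi'(y)Dv'=\varphi(e_S\pi(y)Dv)\qquad(y\in G,\ D\in U(\lieg)).
$$
Corollary \ref{cor:estimate}, with $s$ large, bounds each $\|Dv'\|$ by a continuous seminorm of $v$. So $v\mapsto v'$ is well defined and continuous. By (ii) it is defined on a dense subspace, which gives existence and uniqueness of the extension.
\end{proof}

\subsection*{Global characters}

Harish-Chandra's construction of the character uses a bound on the multiplicities of all $K$-types. It can be replaced by a spectral condition on finitely many of them.

\begin{theorem}\label{thm:character}
Let $(\pi,B)$ be a representation on a Hilbert space, not necessarily unitary, which is generated by $S_0$ and has exponent $m$ for an equivalent norm. Suppose that $(\Delta+c)^{-k}$ is of trace class on $B_S$ for some $c$ and $k$. Then $\pi(f)$ is of trace class for all $f\in C_c^\infty(G)$, and $f\mapsto\tr\pi(f)$ is an invariant distribution.
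\end{theorem}

\begin{proof}
For $a\in e_S\cA_me_S$ we have $\pi(a)=(\Delta+c)^{-k}e_S\,\pi((\Delta+c)^k*a)$. So the trace norm of $\pi(a)$ is bounded by a continuous seminorm of $a$. By \eqref{eq:J}, $\pi(f)=\pi(T)$ is of trace class. Continuity in $f$ follows from the closed graph theorem, and invariance is clear.
\end{proof}

\section{Generators of induced representations}\label{sec:generators}

\begin{proposition}\label{prop:generators}
Let $(\pi_\lambda,E)$ be a family and $R>0$. There are a finite-dimensional subspace $\Xi\subseteq E_K$, an element $X\in\liea_0$, and linear maps
$$
w_n(\lambda):E\to C(K,\Xi),\qquad n\geq0,
$$
holomorphic for $|\re\lambda|<R$, such that
\begin{equation}\label{eq:generate}
v=\sum_{n\geq0}\int_K\pi_\lambda(k\exp nX)\,(w_n(\lambda)v)(k)\,dk\qquad(v\in E).
\end{equation}
For every $s$ there are $l$ and a continuous seminorm $p$ on $E$ with
\begin{equation}\label{eq:wbound}
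\|w_n(\lambda)v\|_\infty\leq e^{-sn}(1+|\lambda|)^l\,p(v).
\end{equation}
\end{proposition}

\begin{proof}
{\em Step 1: A Dirac sequence.} We first treat the spherical principal series on $E=C^\infty(K/M)$, for $\lambda\in\liea^*$ such that $\re\lambda$ is bounded and $\re\lambda-\rho$ is dominant. Write $g\in\kappa(g)e^{H(g)}N$, so that $(\pi_\lambda(g){\bf1})(k)=e^{-(\lambda+\rho)H(g^{-1}k)}$. Normalize the measure on $\bar N$ so that $d\omega(u)=e^{-2\rho H(u)}du$ has mass one. By the formula of Gindikin and Karpelevich \cite[Ch.~IV, \S6]{He} and Stirling's formula, the function
$$
c(\lambda)=\int_{\bar N}e^{-(\lambda-\rho)H(u)}d\omega(u)
$$
has no zeros in our region, and $c(\lambda)^{-1}$ has polynomial growth there.

Fix a strictly dominant $X$ and put $a_n=\exp nX$, $u_n=a_nua_n^{-1}$ and
$$
P_n=c(\lambda)^{-1}a_n^{\rho-\lambda}\,\pi_\lambda(a_n){\bf1}.
$$
For $\phi\in C^1(K/M)$ the invariant pairing of $\pi_\lambda$ with $\pi_{-\lambda}$ and the substitution $k=\kappa(u)$ give
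$$
c(\lambda)\int_KP_n(k)\phi(k)\,dk=\int_{\bar N}e^{(\lambda-\rho)(H(u_n)-H(u))}\phi(\kappa(u_n))\,d\omega(u).
$$
We have $0\leq\eta H(u_n)\leq\eta H(u)$ for dominant $\eta$. So the exponential factor here and the one defining $c(\lambda)$ have modulus at most one. The set $|\log u|>t$ has $\omega$-measure $O(t^{-\epsilon})$ for some $\epsilon>0$, because $e^{\rho H/2}$ is $\omega$-integrable and grows at least like a positive power of $|\log u|$. Take $t=e^{\epsilon_1n}$ with $\epsilon_1$ small. On the complementary set $|\log u_n|\leq e^{-\epsilon_2n}$ with $\epsilon_2>0$. There the integrand differs from $e^{-(\lambda-\rho)H(u)}\phi(1)$ by at most $C(1+|\lambda|)e^{-\epsilon_2n}\|\phi\|_{C^1}$. Hence, for suitable $l_0$ and $\epsilon>0$,
$$
\Big|\int_KP_n\phi\,dk-\phi(1)\Big|\leq C(1+|\lambda|)^{l_0}e^{-\epsilon n}\|\phi\|_{C^1}.
$$
This estimate holds for vector-valued $\phi$ as well.

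Define $I_nv=\int_Kv(k)\,\pi_\lambda(k)P_n\,dk$ and $Q_n=1-I_n$. The operator $I_n$ is right convolution with $P_n$, and it preserves each $E_\gamma$. For $v\in E_\gamma$ apply the last estimate to the $L^2(K)$-valued function $\phi(k)=\int_Mv(\,\cdot\,m^{-1}k^{-1})\,dm$. In the $L^2$-operator norm on $E_\gamma$ we obtain
\begin{equation}\label{eq:dirac}
\|Q_n\|\leq C_0|\gamma|(1+|\lambda|)^{l_0}e^{-\epsilon n}.
\end{equation}

{\em Step 2: Exact inversion.} The first $n$ for which $Q_n$ is small depends on $\lambda$. To preserve holomorphy we use the partition of unity
$$
1=\int_{\liea_0^*}e^{\langle\lambda-i\eta,\lambda-i\eta\rangle}d\eta,
$$
with a suitable Lebesgue measure. Let $n_0=n_0(\gamma,\eta)\geq0$ be minimal such that $C_0|\gamma|(1+|\eta|)^{l_0}e^{-\epsilon n_0}\leq1$, and put $b=1+|\lambda-i\eta|$. By \eqref{eq:dirac}, $\|Q_{n_0+j}\|\leq b^{l_0}e^{-\epsilon j}$ for $j\geq0$. Therefore, for $n=n_0+j$ and every $s\geq0$,
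\begin{equation}\label{eq:product}
e^{sn}\|Q_{n-1}\cdots Q_{n_0}\|\leq e^{sn_0}e^{sj}b^{l_0j}e^{-\epsilon j(j-1)/2}\leq C_s\,e^{sn_0}e^{C(\log b)^2}.
\end{equation}
In particular the telescoping series $\sum_{n\geq n_0}I_nQ_{n-1}\cdots Q_{n_0}$ converges to the identity of $E_\gamma$. For $v\in E_\gamma$ put
$$
v_n(\lambda)=\int_{\{\eta\,:\,n_0(\gamma,\eta)\leq n\}}e^{\langle\lambda-i\eta,\lambda-i\eta\rangle}\,Q_{n-1}\cdots Q_{n_0}v\,d\eta.
$$
This is holomorphic in $\lambda$, and $v=\sum_nI_nv_n(\lambda)$. We have $e^{\epsilon n_0}\leq C|\gamma|(1+|\lambda|)^{l_0}b^{l_0}$, and the Gaussian dominates the factors in \eqref{eq:product} which depend on $b$. So
$$
e^{sn}\|v_n(\lambda)\|_2\leq C_s\big(|\gamma|(1+|\lambda|)^{l_0}\big)^{s/\epsilon}\|v\|_2.
$$
Take $\Xi=\CC{\bf1}$ and
$$
(w_n(\lambda)v)(k)=c(\lambda)^{-1}a_n^{\rho-\lambda}\,v_n(\lambda)(k)\,{\bf1}.
$$
On $E_\gamma$ the supremum norm is bounded by a fixed power of $|\gamma|$ times the $L^2$-norm. Summing over the Fourier series of a smooth $v$ we get \eqref{eq:generate} and \eqref{eq:wbound}.

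{\em Step 3: General families.} The conclusion is preserved by tensoring with a finite-dimensional representation $F$. Indeed $\pi_\lambda(x)\xi\otimes f$ is the translate by $x$ of $\xi\otimes x^{-1}f$, and the norm of $x^{-1}$ on $F$ is $O(e^{Cn})$ for $x=ka_n$.

It also passes to a quotient family, provided that the quotient map does not depend on $\lambda$ and its source is the space of smooth sections of a homogeneous vector bundle over $K/M$. For the kernel is closed and $K$-stable, so its $L^2$-orthogonal complement furnishes a continuous linear section.

We may assume $MAN\subseteq P$. By Casselman's subrepresentation theorem and the Casselman--Wallach theorem for $L$, $\tau$ is a quotient of a smooth principal series of $L$. So $\pi_\lambda$ is a quotient of a principal series $\Ind_{MAN}^G(\sigma\otimes e^{\lambda_0+\lambda})$. The representation $\sigma$ of $M$ occurs in an irreducible algebraic representation of the Levi subgroup $MA$. Twist this by a large negative even power of $\det\Ad|_\lien$, which is trivial on $M$. By highest weight theory it then becomes $F/\lien F$ for a finite-dimensional representation $F$ of $G$. Thus $F$ has an $MAN$-quotient $\sigma\otimes e^{-\mu}$, with $\mu$ as dominant as we wish. Consequently $\pi_\lambda$ is a quotient of
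$$
\Ind_{MAN}^G(e^{\lambda_0+\lambda+\mu})\otimes F.
$$
In the compact picture all these maps are independent of $\lambda$. For large $\mu$, Steps 1 and 2 apply to the first factor.
\end{proof}

\section{Multipliers}

For $V=\lieh^*$ or $V=\liea_L^*$ let $\cO_R(V)$ be the Fr\'echet space of holomorphic functions on the tube $|\re\lambda|<R$ which decrease rapidly on each smaller closed tube.

\begin{lemma}\label{lem:divide}
Let $h$ be a non-zero polynomial, and let $\psi\in\cO_R(V)$ be such that $\psi/h$ is holomorphic. Then $\psi/h\in\cO_R(V)$, and it depends continuously on $\psi$.
\end{lemma}

\begin{proof}
For $\delta>0$ the standard division inequality bounds $|(\psi/h)(\lambda)|$ by $C_{h,\delta}$ times the supremum of $|\psi|$ on the ball of radius $\delta$ about $\lambda$.
\end{proof}

We regard elements of $\cA_m\otimes S(\lieh)$ as $\cA_m$-valued polynomials on $\lieh^*$.

\begin{proposition}\label{prop:multiplier}
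Fix $m$ and a $K$-type $\gamma$. For all sufficiently large $R$ there are a finite-dimensional subspace $\mathcal P\subseteq S(\lieh)$ and a continuous linear map
$$
\cO_R(\lieh^*)\to e_\gamma\cA_me_\gamma\otimes\mathcal P,\qquad\psi\mapsto\psi^\flat,
$$
with the following property. If $\pi$ is an irreducible admissible Banach representation of exponent $m$, and $\Lambda$ with $|\re\Lambda|<R$ represents its infinitesimal character, then
$$
\pi(\psi^\flat(\Lambda))=\psi(\Lambda)\,\pi(e_\gamma).
$$
\end{proposition}

\begin{proof}
Let $\mu\in C_c^\infty(\lieh_\RR)^W$ be supported in the ball of radius $r$, and put $\hat\mu(\Lambda)=\int e^{\Lambda(Y)}\mu(Y)\,dY$. Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar} attaches to $f\in e_\gamma C_c^\infty(G)e_\gamma$ a function $f_\mu$ in the same space with
$$
\pi(f_\mu)=\hat\mu(\Lambda_\pi)\pi(f)
$$
for all irreducible admissible $\pi$, where $\Lambda_\pi$ is the infinitesimal character. If $f$ is supported where $\log\|g\|\leq r'$, then $f_\mu$ is supported where $\log\|g\|\leq r+r'$. By (c) we have $|\re\Lambda_\pi|\leq c_\gamma$ on the part of the Plancherel spectrum which contains $\gamma$. Hence
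$$
\|f_\mu\|_2\leq e^{c_\gamma r}\|\mu\|_1\|f\|_2.
$$
In particular the construction extends to continuous $f$ with compact support.

On $\gamma$ the element $\Delta$ agrees with an element of $Z(\lieg)$. So \eqref{eq:parametrix} gives $e_\gamma=f_0+z*f_1$ with $z\in Z(\lieg)$ and $f_0,f_1\in e_\gamma C_c(G)e_\gamma$. Let $Z(\lieg)$ act on $\mu$ by the differential operators which multiply $\hat\mu$ by the infinitesimal character, and put
$$
\mu^\sharp=(f_0)_\mu+(f_1)_{z\mu}.
$$
Then $\pi(\mu^\sharp)=\hat\mu(\Lambda_\pi)\pi(e_\gamma)$, and $\mu\mapsto\mu^\sharp$ is $Z(\lieg)$-linear. Balls in $G$ have at most exponential volume, so the Cauchy--Schwarz inequality gives
$$
\|\mu^\sharp\|_{L^1_m}\leq Ce^{(m+c)r}\|\mu\|_{C^k},
$$
with $c$ depending only on $G$ and $\gamma$. Now convolve $\mu^\sharp$ with \eqref{eq:parametrix} on the left and with its mirror image on the right. The powers of $\Delta$ act on $\mu^\sharp$ through $Z(\lieg)$, and any given derivatives can be put on the functions in \eqref{eq:parametrix}. So every continuous seminorm of $\cA_m$ satisfies a bound of the same form, with larger $C$ and $k$ but with the same $c$.

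Let $R>m+c$. A $W$-invariant $\psi\in\cO_R(\lieh^*)$ equals $\hat\mu$ for a smooth $W$-invariant $\mu$ all of whose derivatives are $O(e^{-R'|Y|})$ for every $R'<R$. Write $\mu=\sum_r\mu_r$ using a radial partition of unity with shells of bounded width. Then $\psi^\flat=\sum_r\mu_r^\sharp$ converges in $\cA_m$, depends continuously on $\psi$, and has the required property.

The general case reduces to this one by an argument of Ra\"is, cf.\ \cite{CD}. Let $\varpi$ be the product of the positive roots. The algebra $S(\lieh)$ is free over $S(\lieh)^W$, and the pairing $(p,q)\mapsto\varpi^{-1}\sum_w\sgn(w)\,w(pq)$ is perfect. Let $p_j$ and $q_j$ be dual bases. By Lemma \ref{lem:divide} the functions
$$
\psi_j=\varpi^{-1}\sum_{w\in W}\sgn(w)\,w(q_j\psi)
$$
lie in $\cO_R(\lieh^*)^W$ and depend continuously on $\psi$. The identity $\psi=\sum_jp_j\psi_j$ holds for polynomials. At a regular point it involves only the values of $\psi$ on one $W$-orbit, so it holds in general. Put $\psi^\flat=\sum_j\psi_j^\flat\otimes p_j$.
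\end{proof}

\section{Factorization through finitely many $K$-types}\label{sec:factor}

An {\em $(m,S)$-modification} of $f\in C_c^\infty(G)$ is an element $g=f-T$ with $T\in\cJ_{m,S}\otimes S(\lieh)$. It remains one if we decrease $m$ or enlarge $S$. Sums and products of modifications are modifications of the corresponding sums and products. The theorem of Dixmier and Malliavin therefore gives the following principle.
\begin{itemize}
\item[(P)] Let $\mathcal G_1,\dots,\mathcal G_n$ be sets, each of which contains an $(m,S)$-modification of every $f$. Then every $f$ has an $(m,S)$-modification which is a finite sum of products $g_1*\cdots*g_n$ with $g_i\in\mathcal G_i$.
\end{itemize}
For a family attached to $(P,\tau,\Lambda_\tau)$ we write $\pi_\lambda[g]=\pi_\lambda(g(\Lambda_\tau+\lambda))$. For bounded $\re\lambda$ this is defined as soon as $m$ is large.

\begin{proposition}\label{prop:induction}
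Let $(\pi_\lambda,E)$ be a family and $R>0$. For every sufficiently large $m$ there is an $S$ such that each $f\in C_c^\infty(G)$ has an $(m,S)$-modification $g$ with $\pi_\lambda[g]=0$ for $|\re\lambda|<R$.
\end{proposition}

\begin{proof}
We use induction on $\dim\liea_L$. The order of the following choices matters. Take $m$ so large that $\|\pi_\lambda(x)\|\leq C\|x\|^m$ for $|\re\lambda|<R$, and fix a $K$-type $\gamma$ of $E$. Choose $R_0\geq R+|\Lambda_\tau|$ large enough for Proposition \ref{prop:multiplier}, and put $R_1=R_0+|\Lambda_\tau|$. Let $\mathcal T\subseteq\liea_L^*$ be the tube of radius $R_1$. Apply Proposition \ref{prop:generators} on $\mathcal T$ to the family and to its contragredient. This gives data $\Xi,X,w_n$ and $\Xi',X',w'_n$. Choose $S_1$ such that the space $\Xi\otimes\Xi'$ of finite rank operators lies in $\End(E_{S_1})$.

{\em Step 1: The reducibility locus.} Let $\mathcal H$ be the algebra of bi-$K$-finite distributions on $G$ supported on $K$. Consider the $\CC[\lambda]$-submodule $\mathcal M$ of $\End(E_{S_1})[\lambda]$ generated by the elements
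$$
\pi_\lambda(u*u'),\qquad u\in e_{S_1}\mathcal He_\gamma,\quad u'\in e_\gamma\mathcal He_{S_1}.
$$
If $\pi_\lambda$ is irreducible, their values at $\lambda$ span $\End(E_{S_1})$ by the density theorem. So the support of $\End(E_{S_1})[\lambda]/\mathcal M$ is an algebraic set contained in the countable union of real hyperplanes in (b). By Baire's theorem, on each irreducible component some function $\langle\alpha,\lambda\rangle$ has constant real part on an open subset, and hence is constant. The Nullstellensatz now gives a product $d$ of functions $h(\lambda)=\langle\alpha,\lambda\rangle-c$, repetitions allowed, with
\begin{equation}\label{eq:d}
d\cdot\End(E_{S_1})\subseteq\mathcal M.
\end{equation}
If $L=G$ we have $d=1$, and the next step is empty. This includes the beginning of the induction.

{\em Step 2: Vanishing along a hyperplane.} Let $h$ be a factor of $d$. Its zero set is $\lambda_0+\liea_{L'}^*$, where $L'\supsetneq L$ is a Levi subgroup with $\dim\liea_{L'}=\dim\liea_L-1$. Let $P'$ be a parabolic subgroup with Levi factor $L'$, and let $\tau_1,\dots,\tau_r$ be the composition factors of $\Ind_{P\cap L'}^{L'}(\tau\otimes e^{\lambda_0})$. By (a) and induction in stages, each composition factor of $\pi_{\lambda_0+\lambda'}$ occurs in the member with parameter $\lambda'$ of one of the families attached to
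$$
(P',\tau_i,\Lambda_\tau+\lambda_0),\qquad1\leq i\leq r.
$$
Apply the induction hypothesis to these families, with radius $R_1+|\lambda_0|$. We choose a common exponent $m_1\geq m$ for all $i$ and $h$, so large that $\cA_{m_1}$ also acts in $\pi_\lambda$ for all $\lambda\in\mathcal T$. We get a common set $S_2$.

Let $Y$ be the zero set of $h$ in $\mathcal T$. By (P), every $f$ has an $(m_1,S_2)$-modification $g$ such that $g(\Lambda_\tau+\lambda)$ kills all composition factors of $\pi_\lambda$, for all $\lambda\in Y$. Here we use that this property depends only on $K$-finite matrix coefficients, and so is independent of the globalization. A product of $n$ such modifications kills $\pi_\lambda$ for $\lambda$ in the set $Y_n\subseteq Y$ where the length is at most $n$. If $Y$ is not empty, then by Baire's theorem some $Y_n$ is dense in a non-empty open subset of $Y$. Since $Y$ is connected and $\pi_\lambda[g]$ is holomorphic, the product then kills $\pi_\lambda$ on all of $Y$. Using (P) again, every $f$ has an $(m_1,S_2)$-modification $g$ with $\pi_\lambda[g]=0$ on $Y$.

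{\em Step 3: Division.} Let $(v_i)$ be an orthonormal basis of $E_K$ consisting of isotypic vectors, of types $\gamma_i$, and let $(v_i^*)$ be the dual basis. The number of $i$ with $|\gamma_i|\leq t$ grows polynomially in $t$. Each continuous seminorm of $v_i$ or $v_i^*$ grows polynomially in $|\gamma_i|$, because $\Delta$ and $2\Omega_K$ differ by a scalar on $\pi_0$.

For $g\in\cA_{m_1}\otimes S(\lieh)$ the matrix entries of $\pi_\lambda[g]$ are holomorphic on $\mathcal T$. Applying powers of $\Omega$, and powers of $\Omega_K$ on both sides, to $g$ shows that they decrease rapidly in $\lambda$, $|\gamma_i|$ and $|\gamma_j|$. This decay is preserved by matrix multiplication and, by Lemma \ref{lem:divide}, by division by $h$. We apply (P) to the modifications of Step 2, one for each factor of $d$. Thus a given $f$ has an $(m_1,S_2)$-modification $g$ with
\begin{equation}\label{eq:divisible}
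\pi_\lambda[g]=d(\lambda)\sum_{i,j}b_{ij}(\lambda)\,v_i\otimes v_j^*\qquad(\lambda\in\mathcal T).
\end{equation}
Here $b_{ij}\in\cO_{R_1}(\liea_L^*)$, and every seminorm of $b_{ij}$ decreases rapidly in $|\gamma_i|$ and $|\gamma_j|$.

{\em Step 4: Removing the remainder.} Let $Z=(\NN\times K)^2$. For $z=(n,k,n',k')$ put $x(z)=k\exp nX$, $y(z)=(k'\exp n'X')^{-1}$, and
$$
C(\lambda,z)=\sum_{i,j}b_{ij}(\lambda)\,(w_n(\lambda)v_i)(k)\otimes(w'_{n'}(\lambda)v_j^*)(k')\ \in\ \Xi\otimes\Xi'.
$$
By \eqref{eq:wbound}, every seminorm of $C(\cdot,z)$ in $\cO_{R_1}(\liea_L^*)\otimes\Xi\otimes\Xi'$ is $O(e^{-s(n+n')})$ for all $s$. Inserting \eqref{eq:generate} for $v_i$ and $v_j^*$ in \eqref{eq:divisible} gives
$$
\pi_\lambda[g]=\int_Z\pi_\lambda(x(z))\,d(\lambda)C(\lambda,z)\,\pi_\lambda(y(z))\,dz.
$$
By \eqref{eq:d} there are finitely many pairs $u_l,u_l'$ as in Step 1 with
$$
d(\lambda)C(\lambda,z)=\sum_l\psi_l(\lambda,z)\,\pi_\lambda(u_l*u_l'),
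$$
where the scalar functions $\psi_l$ obey the same bounds as $C$. We extend them to $\lieh^*$ by
$$
\psi_l(\Lambda_\tau+\lambda+\nu,z):=\psi_l(\lambda,z)\,e^{\langle\nu,\nu\rangle}\qquad(\nu\perp\liea_L^*).
$$
This extension is a continuous map $\cO_{R_1}(\liea_L^*)\to\cO_{R_0}(\lieh^*)$. So Proposition \ref{prop:multiplier} applies, and
$$
T=\sum_l\int_Z\delta_{x(z)}*u_l*\psi_l(\cdot,z)^\flat*u_l'*\delta_{y(z)}\,dz
$$
lies in $\cJ_{m,S_1}\otimes S(\lieh)$. For $|\re\lambda|<R$ we have $\pi_\lambda[T]=\pi_\lambda[g]$ whenever $\pi_\lambda$ is irreducible. By (b) and continuity this holds for all such $\lambda$. Hence $g-T$ is an $(m,S_1\cup S_2)$-modification of $f$ with the required property. The sets $S_1$ and $S_2$ do not depend on $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
We may increase $m$. By (c) only finitely many of the families carrying the Plancherel measure contain a $K$-type in $S_0$. Let $\Pi$ be the set of their members with imaginary parameter. Apply Proposition \ref{prop:induction} to these families, with $R=1$ and with common $m$ and $S$.

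If $g(\Lambda)$ is a modification of $f$, then so is $g(w^{-1}\Lambda)$ for $w\in W$. Use (P) with one factor for each family and each $w$. We obtain a modification $g$ of $f$ such that $\pi(g(\Lambda))=0$ for all $\pi\in\Pi$ and {\em all} representatives $\Lambda$ of the infinitesimal character of $\pi$. After averaging over $W$, the polynomial coefficients of $g$ lie in $S(\lieh)^W\cong Z(\lieg)$. Replace them by the corresponding elements of $Z(\lieg)$, under which $\cJ_{m,S}$ is stable. This gives $T\in\cJ_{m,S}$ with $\pi(f-T)=0$ for all $\pi\in\Pi$.

For every $x\in G$ the integrable functions
$$
(f-T)*\delta_x*e_{S_0}\qquad\text{and}\qquad e_{S_0}*\delta_x*(f-T)
$$
then act by zero in all representations listed in (c). By the Plancherel theorem they act by zero on $L^2(G)$, so they vanish. Now let $(\pi,B)$ be a Banach representation of exponent $m$. The vanishing of the first function shows that $\pi(f-T)=0$ if $B$ is generated by $S_0$. The vanishing of the second shows the same if $B$ is cogenerated by $S_0$.
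\end{proof}

\end{document}
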